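\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\newtheorem*{thmalt}{Theorem 1'}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\maxcut}{maxcut}
\newcommand{\Shrink}{\textsc{Shrink}}

\title{The Time Complexity of Testing Satisfiability\\ via the Container Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the time needed to test satisfiability in the dense model, for every constraint language over a finite domain. Either $\poly(1/\epsilon)$ time suffices, or there is an integer $t\ge2$, computable from the language, for which the time complexity is $\exp(\tilde\Theta(\epsilon^{-1/(t-1)}))$. The lower bound assumes the Exponential Time Hypothesis, and every value of $t$ occurs. For $k$-SAT and for hypergraph $2$-colorability the exponent is $\epsilon^{-1/2}$, the square root of the number of variables that a tester must sample. The same algorithm satisfies $99\%$ of the clauses of any satisfiable $3$-CNF formula with $n$ variables and $dn$ distinct clauses in time $\exp(\tilde O(n/\sqrt d))$. We also classify the time needed to estimate the distance to satisfiability for Boolean languages, and show that the $\exp(O(\epsilon^{-2}))$ running time of the approximation schemes for dense Max-Cut is optimal under Gap-ETH. Our algorithms rest on a new container lemma in which each container is an instance of an easier constraint satisfaction problem.
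\end{abstract}

\section{Introduction}

How much computation does a property tester need after it has drawn its sample? The testers of Goldreich, Goldwasser, and Ron~\cite{GGR98} for colorability, cliques, and cuts read a tiny part of their input, but then spend exponential time searching it. Blais and Seth~\cite{BS25} used the container method to obtain much smaller samples. They asked whether the method can also reduce the running time of testers and approximation algorithms, and whether hypergraph containers have uses in testing beyond graphs. We answer these questions for constraint satisfaction problems, in the following framework.

A \emph{constraint language} $\Gamma$ is a finite list of $r$-ary relations over a finite domain $D$. (Shorter relations can be padded with dummy coordinates.) An \emph{instance} of $\CSP(\Gamma)$ on a set $V$ of $n$ variables is a set $\Phi$ of \emph{constraints} $(R,e)$ with $R\in\Gamma$ and $e\in V^r$. An assignment $x\colon V\to D$ \emph{violates} $(R,e)$ if $x(e)\notin R$. Let $\opt(\Phi)$ be the minimum number of violated constraints, divided by $n^r$. The instance is \emph{$\epsilon$-far} from satisfiable if $\opt(\Phi)\ge\epsilon$.

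An \emph{$\epsilon$-tester} can sample a variable, or ask whether a constraint belongs to $\Phi$, in one step. It must accept satisfiable instances and reject $\epsilon$-far ones, each with probability at least $2/3$. Its running time is measured as a function of $\epsilon$, in the worst case over all $n$. Constants may depend on $\Gamma$ throughout.

Our lower bounds assume the Exponential Time Hypothesis (ETH) or its gap version (Gap-ETH), both for randomized algorithms. They are stated in Section~\ref{sect:hard}.

\subsection{Testing Satisfiability}

Alon and Shapira~\cite{AS03} showed that satisfiability can be tested by sampling $O(1/\epsilon^2)$ variables and checking whether the induced instance is satisfiable. Sohler~\cite{Soh12} reduced the sample to $\tilde O(1/\epsilon)$ variables.\footnote{The notation $\tilde O$, $\tilde\Omega$, $\tilde\Theta$ hides factors polylogarithmic in $1/\epsilon$, or in $n$ when the bound is a function of $n$. Sections~\ref{sect:proof1} and~\ref{sect:proof2} contain the precise statements.} Blais and Seth~\cite{BS25,BS24} improved the dependence on the domain size and the arity, and Xu~\cite{Xu26} obtained $O(1/\epsilon)$ for graph coloring with a fixed number of colors. In general $\Omega(1/\epsilon)$ samples are necessary, since all the constraints may pass through $O(\epsilon n)$ variables.

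When $\CSP(\Gamma)$ is NP-complete, these testers run in time $\exp(\tilde O(1/\epsilon))$. For graph $3$-colorability, blowing up a sparse hard instance shows that one cannot do much better. We are not aware of an earlier improvement on the exponent $1/\epsilon$ for any NP-complete language. It turns out that many languages admit one, including all the Boolean languages.

The correct exponent depends on how many free coordinates a constraint needs in order to be hard. Recall that $\Gamma$ is a \emph{core} if every map $D\to D$ that preserves all its relations is a bijection. Restricting $\Gamma$ to a smallest image of such a map gives a core and does not change $\opt(\Phi)$ for any $\Phi$. A \emph{slice} of a relation is obtained by fixing some of its coordinates (possibly none, but not all) to constants. For a core $\Gamma$, let $\Gamma_j$ be the language of all slices of its relations that have at most $j$ free coordinates.

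By the dichotomy theorem of Bulatov~\cite{Bul17} and Zhuk~\cite{Zhu20}, each problem $\CSP(\Gamma_j)$ is in P or NP-complete, according to a decidable algebraic criterion. Define
\[
t(\Gamma)=\min\{j:\ \Gamma_j\text{ is on the NP-complete side of the dichotomy}\},
\]
with $t(\Gamma)=\infty$ if there is no such $j$. For a general language, $t(\Gamma)$ is the value for its core. Unary languages are tractable, so $t(\Gamma)\ge2$.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be any constraint language and let $t=t(\Gamma)$. If $t=\infty$, then $\CSP(\Gamma)$ can be $\epsilon$-tested in time $\poly(1/\epsilon)$. Otherwise it can be $\epsilon$-tested in time $\exp(\tilde O(\epsilon^{-1/(t-1)}))$, and under ETH it requires time $\exp(\tilde\Omega(\epsilon^{-1/(t-1)}))$.
\end{theorem}

Some examples follow. They are justified at the end of Section~\ref{sect:proof1}.

\begin{center}
\begin{tabular}{lcc}
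\hline
Problem & $t$ & Time complexity\\
\hline
Graph $k$-colorability, $k\ge3$ & $2$ & $\exp(\tilde\Theta(\epsilon^{-1}))$\\
$k$-SAT, $k\ge3$ & $3$ & $\exp(\tilde\Theta(\epsilon^{-1/2}))$\\
$2$-colorability of $r$-uniform hypergraphs, $r\ge3$ & $3$ & $\exp(\tilde\Theta(\epsilon^{-1/2}))$\\
A suitable Boolean relation of arity $r\ge3$ & $r$ & $\exp(\tilde\Theta(\epsilon^{-1/(r-1)}))$\\
\hline
\end{tabular}
\end{center}

The upper bound is also of interest when the entire instance is given as input, because it applies to instances that are far from dense.

\begin{thmalt}[Formulation for approximation algorithms]
Let $t=t(\Gamma)<\infty$. There is a deterministic algorithm that, given $\delta\in(0,1]$ and a satisfiable instance with $n\ge2$ variables and $m\ge1$ constraints, finds an assignment violating fewer than $\delta m$ constraints in time
\[
\exp\left(O\Big(\big(\tfrac{n^r}{\delta m}\big)^{1/(t-1)}\log^{O(1)}n\Big)\right).
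\]
\end{thmalt}

For satisfiable $3$-CNF formulas with $dn$ distinct clauses, the running time is $\exp(\tilde O(n/\sqrt{\delta d}))$. For constant $\delta$, this is subexponential as soon as $d$ exceeds a fixed power of $\log n$. By comparison, the subexponential approximation scheme of Fotakis, Lampis, and Paschos~\cite{FLP16} for Max-$3$-SAT needs more than $n^2$ clauses, and they showed that this density is necessary when the formula need not be satisfiable. So the promise of satisfiability lowers the threshold from about $n^2$ clauses to about $n$.

\subsection{Estimating the Distance to Satisfiability}

A harder task is to estimate $\opt(\Phi)$ within $\pm\epsilon$. The basic example is to estimate $\maxcut(G)/n^2$ for a graph $G$ on $n$ vertices. The algorithm of~\cite{GGR98} takes time $\exp(\tilde O(\epsilon^{-3}))$. Frieze and Kannan~\cite{FK99} improved this to $\exp(\tilde O(\epsilon^{-2}))$, and Mathieu and Schudy~\cite{MS08} to $\exp(O(\epsilon^{-2}))$. The last bound holds for every constraint language~\cite{Yar14}, and it now also follows from the $O(\epsilon^{-2})$ sample bounds of Bender and Krauthgamer~\cite{BK26} and Bei and Wu~\cite{BW26}.

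Blowing up a sparse hard instance gives only the lower bound $\exp(\Omega(1/\epsilon))$. Our second result closes this gap.

\begin{theorem}\label{thm:est}
Under Gap-ETH, estimating $\maxcut(G)/n^2$ within $\pm\epsilon$ has time complexity $\exp(\Theta(\epsilon^{-2}))$. Moreover, under Gap-ETH, for every Boolean language the time complexity of estimating $\opt(\Phi)$ within $\pm\epsilon$ is either $\poly(1/\epsilon)$ or $\exp(\Theta(\epsilon^{-2}))$.
\end{theorem}

The two cases are those of Creignou's dichotomy for exact optimization~\cite{Cre95}. The closest lower bound that we know of is in a recent preprint of Golowich~\cite{Gol26}. It obtains the dependence $\epsilon^{-2}$ in the exponent for free games and Nash equilibria, where the alphabet grows with the input.

Together, the two theorems show that for $3$-SAT the exponent is $\epsilon^{-1/2}$ for testing and $\epsilon^{-2}$ for estimation.

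\subsection{Proof Overview and the Container Method}

The container method~\cite{KW82,BMS15,ST15} covers the independent sets of a hypergraph by a small family of sets, each determined by a short \emph{fingerprint}. For a CSP, as in~\cite{BS24}, a container is a list of permitted values for each variable, and the fingerprints have length about $1/\epsilon$. Zamir~\cite{Zam23} used containers to speed up exact algorithms on sufficiently regular instances.

An algorithm does not need its containers to be as simple as lists. It only needs to be able to solve them. Our main lemma shows that more expressive containers have much shorter fingerprints. It makes no regularity assumption on the instance.

\begin{lemma}[CSP Container Lemma]\label{lem:container}
Fix a language $\Gamma$ and $j\ge1$, and let $\Gamma_j$ consist of the slices of $\Gamma$ with at most $j$ free coordinates. Given an instance $\Phi$ of $\CSP(\Gamma)$ on $n\ge2$ variables and $\epsilon\in(0,1]$, one can list, in time
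\[
\exp\big(O(\epsilon^{-1/j}\log^{O(1)}n)\big),
\]
a collection $\mathcal C$ of instances of $\CSP(\Gamma_j)$ on the same variables with the following two properties.
\begin{enumerate}
\item Every solution of $\Phi$ is a solution of some $\Psi\in\mathcal C$.
\item Every solution of every $\Psi\in\mathcal C$ violates fewer than $\epsilon n^r$ constraints of $\Phi$.
\end{enumerate}
\end{lemma}

The tester applies the lemma to a sample with $j=t-1$ and solves each container in polynomial time. For $k$-SAT the containers are $2$-CNF formulas.

To see where the saving comes from, consider a $3$-CNF formula with $\epsilon n^3$ clauses. If no pair of variables lies in unusually many clauses, then a fingerprint of $f$ variables acts through its $f^2$ pairs, and $f\approx\epsilon^{-1/2}$ is enough. Longer fingerprints are needed only when the clauses pile up on few pairs. In that case we treat each such pair as a single vertex. We then learn which values the pair can take jointly, and this information is a $2$-CNF formula.

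In general we partition the $r$ coordinates into blocks by minimizing a single product. Comparing the minimizer with finer partitions shows that its blocks have size at most $j$. Comparing it with coarser partitions gives exactly the codegree conditions that the container method requires. What we learn about a block is initially an arbitrary relation, so we finish by enlarging it to an intersection of slices.

The matching lower bound embeds a sparse hard instance of $\CSP(\Gamma_t)$ in a dense instance of $\CSP(\Gamma)$. The lower bound for Max-Cut uses a different idea. Adding up $M$ constraints with random signs produces a quantity of order $\sqrt M$, and a dense graph can compute its absolute value. This gives a gap of order $M^{-1/2}$, where the blow-up gives $M^{-1}$.

\subsection{Discussion}

The results leave several questions open.

\paragraph{Logarithmic factors and samples.}
The bounds in Theorem~\ref{thm:main} differ by a polylogarithmic factor in the exponent, even under Gap-ETH. Our tester also uses $O(\epsilon^{-6})$ samples. Can one tester achieve both $\tilde O(1/\epsilon)$ samples and time $\exp(O(\epsilon^{-1/(t-1)}))$?

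\paragraph{Estimation over larger domains.}
Theorem~\ref{thm:est} is restricted to Boolean languages. Its proof uses the fact that hardness is then always visible in a slice with two free coordinates. We do not know whether exponents other than $2$ occur over larger domains.

\paragraph{Global constraints.}
Lemma~\ref{lem:container} covers every solution, so it remains useful when one also prescribes how often each value is used, as in testing for large cliques. A classification for such problems would need gap versions of their hardness results.

\section{The Container Method}\label{sect:containers}

This section gives the procedure that removes vertices from a container. It is a weighted, partite form of the container algorithms of Balogh, Morris, and Samotij~\cite{BMS15} and Saxton and Thomason~\cite{ST15}. Nenadov and Pham~\cite{NP25} also formulate the method in terms of spread measures. We include a full proof because we need parts of very different sizes and an efficient algorithm.

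\subsection{The Shrinking Procedure}

Fix an integer $f\ge1$. Let $U_1,\dots,U_k$ be disjoint finite sets, called \emph{parts}. Every point of $U_i$ has \emph{weight} $\mu_i>0$, and the weight of $W\subseteq U_i$ is $\mu_i|W|$. For $T\subseteq[k]$, write $U_T=\prod_{i\in T}U_i$ and $\mu_T=\prod_{i\in T}\mu_i$.

Let $\nu$ be a measure on $U_{[k]}$. For $u\in U_T$, write $\nu(u)$ for the total mass of the tuples that extend $u$. A set $I$ of points is \emph{independent} if every tuple of positive mass has a coordinate outside $I$. For $K\ge2$, we call $\nu$ \emph{$K$-spread} if
\begin{enumerate}
\item[(S1)] every part has weight at most $K$;
\item[(S2)] the total mass of $\nu$ is at least $1/K$; and
\item[(S3)] $\nu(u)\le Kf^{|T|-1}\mu_T$ for every nonempty $T\subseteq[k]$ and every $u\in U_T$.
\end{enumerate}

A \emph{fingerprint} is a sequence of symbols, each of which is a point or the stop symbol $\bot$. Algorithm~\ref{alg:shrink} reads it from left to right, and reads $\bot$ if it is exhausted. The algorithm looks for a set $W$ of points of large degree that avoids an independent set $I$. If the fingerprint instead supplies a point of $W\cap I$, that point is used to build a measure on one part fewer.

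\begin{algorithm}[ht]
\caption{$\Shrink(\nu,K)$}\label{alg:shrink}
\KwIn{A $K$-spread measure $\nu$ on $U_{[k]}$, and access to a fingerprint}
\lIf{$k=1$}{\Return the support of $\nu$}
$\sigma\gets$ the zero measure on $U_{[k-1]}$\;
\For{$\ell=1,\dots,f$}{
 Call $u\in U_{[k-1]}$ \emph{saturated} if $\sigma(u_T)\ge2^kK^3f^{|T|-1}\mu_T$ for some nonempty $T\subseteq[k-1]$\;
 $\nu'\gets$ the restriction of $\nu$ to the tuples $(u,w)$ with $u$ not saturated\;
 $W\gets\{w\in U_k:\nu'(w)\ge\mu_k/(4K^2)\}$\;
 Read the next symbol $w$ of the fingerprint\;
 \lIf{$w\notin W$}{\Return $W$}
 $\sigma\gets\sigma+\nu'(\cdot,w)/(f\mu_k)$\;
}
\Return $\Shrink(\sigma,K^{k+4})$\;
\end{algorithm}

\subsection{Container Shrinking Lemma}

\begin{lemma}[Container Shrinking Lemma]\label{lem:shrink}
Let $\nu$ be $K$-spread on $k$ parts. On every fingerprint, $\Shrink(\nu,K)$ reads at most $(k-1)f$ symbols and returns a subset $W$ of one part. This set has weight at least $K^{-(k+4)!}$, and each of its points lies in a tuple of positive mass. For every independent set $I$, there is a fingerprint with symbols in $I\cup\{\bot\}$ for which $W\cap I=\emptyset$.
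\end{lemma}

\begin{proof}
We use induction on $k$. For $k=1$, the support of $\nu$ has weight at least $K^{-2}$ by (S2) and (S3), and it is disjoint from every independent set.

Let $k\ge2$. By (S3), each iteration adds mass at most $K/f$ to $\sigma$, so $\sigma$ always has mass at most $K$. Fix a nonempty $T\subseteq[k-1]$. The number of $u\in U_T$ with $\sigma(u)\ge2^kK^3f^{|T|-1}\mu_T$ is at most $(2^kK^2f^{|T|-1}\mu_T)^{-1}$. By (S3), their total $\nu$-mass is at most $1/(2^kK)$. Summing over $T$ and using (S2), we see that $\nu'$ always has mass at least $1/(2K)$.

By (S1), the points of $U_k\setminus W$ carry $\nu'$-mass at most $1/(4K)$. Hence $W$ carries mass at least $1/(4K)$. Each point carries at most $K\mu_k$, so $W$ has weight at least $1/(4K^2)\ge K^{-4}$. This proves the claims about $W$ when it is returned from within the loop.

Suppose that the loop finishes. Each iteration added mass at least $1/(4K^2f)$, so $\sigma$ has mass at least $1/(4K^2)$. For $u\in U_T$, the value $\sigma(u)$ increases only while it is less than $2^kK^3f^{|T|-1}\mu_T$. By (S3) for $T\cup\{k\}$, each increase is at most
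\[
\frac{Kf^{|T|}\mu_T\mu_k}{f\mu_k}=Kf^{|T|-1}\mu_T.
\]
Since $2^kK^3+K\le K^{k+4}$ and $4K^2\le K^{k+4}$, the measure $\sigma$ is $K^{k+4}$-spread. By induction, the recursive call returns a set of weight at least $(K^{k+4})^{-(k+3)!}=K^{-(k+4)!}$. Every tuple in the support of $\sigma$ extends to one in the support of $\nu$, so the claim about positive mass also follows.

Finally, let $I$ be independent. In each iteration, supply a point of $W\cap I$ if there is one, and supply $\bot$ otherwise. Repeated points are allowed. If $\bot$ is supplied, the returned set avoids $I$. Otherwise every tuple in the support of $\sigma$ extends, by a point of $I$, to a tuple in the support of $\nu$. Thus $I$ is independent for $\sigma$, and induction applies.
\end{proof}

\section{Testing Satisfiability}\label{sect:testing}

In this section we prove the CSP Container Lemma, a sampling lemma, and a hardness reduction, and we combine them to obtain Theorem~\ref{thm:main}. Write $q=|D|$. For $e\in V^r$, let $R_e$ be the intersection of the relations $R$ with $(R,e)\in\Phi$, where the empty intersection is $D^r$. For $A\subseteq[r]$, let $e_A$ be the restriction of $e$ to the coordinates in $A$.

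\subsection{Proof of the CSP Container Lemma}

Set
\[
\epsilon_0=\epsilon/|\Gamma|,\qquad L=(1+\lceil r\log_2n\rceil)^{2^r},\qquad K=2q^rL,
\]
and let $f$ be the least integer with $f^j>(2L)^r/\epsilon_0$.

We maintain a set $E\subseteq V^r$ of unsettled tuples, with $|E|\ge\epsilon_0n^r$. Each round begins with the following construction, in which ties are broken in a fixed way.

\paragraph{Choosing the tuples.}
For $e\in E$ and nonempty $A\subseteq[r]$, let $\deg(e_A)$ be the number of $e'\in E$ with $e'_A=e_A$. Classify the tuples by the vector $(\lfloor\log_2\deg(e_A)\rfloor)_A$, and let $E'$ be a largest class. Then $|E'|\ge|E|/L$, and there are numbers $d_A$ such that
\[
d_A\le\deg(e_A)<2d_A\qquad\text{for all }e\in E'.
\]
Put $N_A=|E|/d_A$. The tuples in $E'$ have at most $N_A$ distinct restrictions to $A$.

\paragraph{Choosing the blocks.}
Let $\pi$ be a partition of $[r]$ into nonempty blocks that minimizes
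\begin{equation}\label{eq:partition}
\prod_{A\in\pi}\frac{N_A}{f}.
\end{equation}
With $\log N_A$ read as an entropy, this type of minimization also appears in the study of multivariate mutual information~\cite{CAEKL15}.

\paragraph{Choosing the measure.}
For each $A\in\pi$, form the part
\[
U_A=\{(A,e_A,a):e\in E',\ a\in D^A\},
\]
and give each of its points weight $1/N_A$. For every $e\in E'$ and every $a\in D^r\setminus R_e$, let $\nu$ put mass $1/|E|$ on the tuple $((A,e_A,a_A))_{A\in\pi}$. For a set $C$ of points, let $\nu[C]$ be the restriction of $\nu$ to the tuples with all coordinates in $C$.

\medskip
The choice of $\pi$ gives both of the properties that we need.

\begin{proposition}\label{prop:blocks}
Every block of $\pi$ has size at most $j$. Moreover, $\nu[C]$ is $K$-spread whenever its mass is at least $1/(2L)$.
\end{proposition}

\begin{proof}
Since $d_A\le n^{r-|A|}$, we have $N_A\ge\epsilon_0n^{|A|}$. For a single coordinate $i$, we have $|E|/L\le|E'|\le2d_{\{i\}}n$, so $N_{\{i\}}\le2Ln$. Splitting a block $A\in\pi$ into singletons cannot decrease~\eqref{eq:partition}. Therefore
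\[
\frac{\epsilon_0n^{|A|}}f\le\frac{N_A}f\le\Big(\frac{2Ln}f\Big)^{|A|}.
\]
This gives $f^{|A|-1}\le(2L)^r/\epsilon_0<f^j$, and so $|A|\le j$.

Each part has weight at most $q^r$, which gives (S1), and (S2) holds by assumption. For (S3), let $T\subseteq\pi$ be a nonempty set of blocks with union $B$. Merging these blocks cannot decrease~\eqref{eq:partition}, so
\[
\frac1{N_B}\le f^{|T|-1}\prod_{A\in T}\frac1{N_A}.
\]
A choice of one point from each part in $T$ determines $e_B$. It therefore extends to at most $2d_Bq^r$ pairs $(e,a)$, whose total mass is at most $2q^r/N_B$. This proves (S3).
\end{proof}

The next observation converts arbitrary information about the blocks into constraints from $\Gamma_j$.

\begin{proposition}\label{prop:widen}
Suppose that sets $P_A\subseteq D^A$, for $A\in\pi$, satisfy $\prod_AP_A\subseteq R_e$. Then one can compute sets $Q_A\supseteq P_A$ such that $\prod_AQ_A\subseteq R_e$ and each $Q_A$ is an intersection of slices of $\Gamma$ with free coordinates $A$.
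\end{proposition}

\begin{proof}
Start with $Q_A=P_A$ and process each block once. When $A$ is processed, replace $Q_A$ by
\[
\Big\{a\in D^A:\ (a,b)\in R_e\text{ for all }b\in\prod_{B\in\pi,\,B\ne A}Q_B\Big\}.
\]
This set contains the old $Q_A$, and the product remains inside $R_e$. The new set is the intersection, over these $b$ and over all $R$ with $(R,e)\in\Phi$, of the slices $\{a:(a,b)\in R\}$. Later steps do not change it.
\end{proof}

Algorithm~\ref{alg:container} turns a fingerprint into a container. Successive calls to $\Shrink$ read successive portions of the same fingerprint.

\begin{algorithm}[ht]
\caption{\textsc{Container Generator}}\label{alg:container}
\KwIn{An instance $\Phi$, parameters $\epsilon$ and $j$, and a fingerprint}
$E\gets V^r$ and $\Psi\gets\emptyset$\;
\While{$|E|\ge\epsilon_0n^r$}{
 Construct $E'$, $\pi$, and $\nu$ from $E$, and set $C\gets\bigcup_{A\in\pi}U_A$\;
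 \While{$\nu[C]$ has mass at least $1/(2L)$}{
  $C\gets C\setminus\Shrink(\nu[C],K)$\;
 }
 \ForEach{$e\in E'$}{
  $P_A\gets\{a\in D^A:(A,e_A,a)\in C\}$ for each $A\in\pi$\;
  \If{$\prod_AP_A\subseteq R_e$}{
   Compute the sets $Q_A$ of Proposition~\ref{prop:widen}\;
   For each $A\in\pi$, add to $\Psi$ the slices that define $Q_A$, applied to $e_A$\;
   Remove $e$ from $E$\;
  }
 }
}
\Return $\Psi$\;
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:container}]
We first bound the length of a run on an arbitrary fingerprint. By Proposition~\ref{prop:blocks} and Lemma~\ref{lem:shrink}, every call to $\Shrink$ removes weight at least $K^{-(r+4)!}$ from $C$. The initial weight is at most $rK$, so a round makes at most $rK^{1+(r+4)!}$ calls.

After these calls, fewer than $|E|/(2L)$ pairs $(e,a)$ contribute to $\nu[C]$. Every $e\in E'$ that occurs in none of these pairs is removed from $E$. Since $|E'|\ge|E|/L$, the round removes at least a $1/(2L)$ fraction of $E$. Hence there are at most $2Lr\ln n+1$ rounds.

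Each call reads at most $rf$ symbols, so a run reads at most
\[
\ell=O(\epsilon^{-1/j}\log^{O(1)}n)
\]
symbols. They come from an alphabet of size at most $2^r(nq)^r+1$, and the run takes time $\poly(n,\ell)$. Let $\mathcal C$ be the collection of outputs over all fingerprints of length $\ell$. It can be listed in the stated time. By Proposition~\ref{prop:blocks}, its members are instances of $\CSP(\Gamma_j)$.

For the first property, let $x$ be a solution of $\Phi$. In every round, the set
\[
I=\{(A,e_A,x(e_A)):e\in E',\ A\in\pi\}
\]
is independent for $\nu$, because $x(e)\in R_e$ for all $e$. By Lemma~\ref{lem:shrink}, we can choose the fingerprint so that no point of $I$ is ever removed from $C$. Then $x(e_A)\in P_A\subseteq Q_A$ whenever constraints are added to $\Psi$. Thus $x$ satisfies the output.

For the second property, let $y$ satisfy any output $\Psi$. For every tuple $e$ that was removed from $E$, we have $y(e)\in\prod_AQ_A\subseteq R_e$. Fewer than $\epsilon_0n^r$ tuples remain at the end, and they carry fewer than $\epsilon n^r$ constraints.
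\end{proof}

\subsection{Sampling an Instance}

To remove the dependence on $n$, we pass to a sample. Given $X=(X_1,\dots,X_s)\in V^s$, let $\Phi_X$ be the instance on $[s]$ that contains $(R,(i_1,\dots,i_r))$ exactly when $(R,(X_{i_1},\dots,X_{i_r}))\in\Phi$. If $\Phi$ is satisfiable, then so is $\Phi_X$. Results like the next lemma are well known~\cite{GGR98,AFKK03,BHHS11}. Any polynomial bound is enough for us, so we give the standard block-by-block argument.

\begin{lemma}[Sampling Lemma]\label{lem:sample}
For each $\eta\in(0,1)$ there is $s=O(\eta^{-6})$ with the following property. If $n\ge s$ and $X_1,\dots,X_s$ are independent and uniform in $V$, then $|\opt(\Phi_X)-\opt(\Phi)|\le\eta$ with probability at least $9/10$.
\end{lemma}

\begin{proof}
The \emph{cost} of an assignment to $[s]$ is the number of constraints of $\Phi_X$ that it violates, divided by $s^r$. An optimal assignment for $\Phi$ induces an assignment of expected cost at most $\opt(\Phi)+O(1/s)$. Changing one $X_i$ changes this cost by $O(1/s)$. McDiarmid's inequality therefore gives the upper bound on $\opt(\Phi_X)$.

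For the lower bound, take integers $B=\Theta(1/\eta)$ and $m=\Theta(1/\eta^2)$, and split $[s]$ into $B$ equal blocks. A \emph{context} specifies one free coordinate in $[r]$, and gives an index $i\in[s]$ and a value in $D$ for each other coordinate. Placing a variable $v$ with value $a$ in the free coordinate, and the variables $X_i$ with their specified values in the others, violates some number of constraints on that tuple. A \emph{rule} is a list of $m$ contexts. It assigns to $v$ the first value that minimizes the sum of these numbers.

We claim that for every $X$ there is one rule for each block such that the resulting assignment has cost at most $\opt(\Phi_X)+O(1/B+1/\sqrt m)$. Start with an optimal assignment and modify the blocks one at a time. Let $y$ be the current assignment and $J$ the next block. Choose a context with a uniform free coordinate, uniform indices, and values given by $y$. Let $g(i,a)$ be the expected number of violations when $X_i$ with value $a$ is placed in it. If $y'$ differs from $y$ only on $J$, then the cost changes by
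\[
\frac rs\sum_{i\in J}\big(g(i,y'_i)-g(i,y_i)\big)+O(1/B^2),
\]
where the error comes from tuples with at least two indices in $J$. A list of $m$ independent contexts estimates each $g(i,a)$ with expected error $O(1/\sqrt m)$. So some rule increases the cost by at most $O(1/(B\sqrt m)+1/B^2)$. Summing over the blocks proves the claim.

Now fix $B$ rules, and condition on the at most $rBm$ variables $X_i$ that they mention. The rules become fixed assignments $x_1,\dots,x_B\colon V\to D$. Consider the random assignment to $V$ that uses an independent uniform choice among $x_1,\dots,x_B$ at each variable. Its expected normalized number of violations is at least $\opt(\Phi)$. The expected cost of our assignment to $[s]$ differs from this quantity by $O(Bm/s+1/n)$, on account of conditioned indices, repeated indices, and repeated variables. By McDiarmid's inequality, the cost is less than $\opt(\Phi)-\eta/2$ with probability $\exp(-\Omega(\eta^2s))$.

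There are $\exp(O(Bm\log s))$ choices of rules. A union bound completes the proof when $B\eta$, $m\eta^2$, and then $s\eta^6$ are chosen to be large enough constants.
\end{proof}

\subsection{Hard Instances}\label{sect:hard}

For a constant $\delta>0$, the \emph{gap problem} is to distinguish satisfiable $3$-CNF formulas with $M$ clauses from \emph{$\delta$-unsatisfiable} ones, in which every assignment violates at least $\delta M$ clauses. Gap-ETH~\cite{Din16,MR17} asserts that for some $\delta>0$, no bounded-error algorithm solves the gap problem in time $2^{o(M)}$.

ETH asserts that no bounded-error algorithm solves $3$-SAT on $N$ variables in time $2^{o(N)}$. By the sparsification lemma~\cite{IPZ01} and Dinur's quasilinear PCP theorem~\cite{Din07}, ETH implies that for some constants $\delta,c>0$ the gap problem cannot be solved in time $2^{O(M/\log^cM)}$.

We also need the algebraic form of the dichotomy theorem. A \emph{Siggers polymorphism} of a language is a map $s\colon D^4\to D$ that preserves all its relations when applied coordinatewise and satisfies $s(a,b,c,a)=s(b,a,b,c)$ for all $a,b,c\in D$. Formally, for a core $\Gamma$, the number $t(\Gamma)$ is the least $j$ for which $\Gamma_j$ has no Siggers polymorphism. A \emph{pp-formula} is an existentially quantified conjunction of constraints and equalities.

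\begin{theorem}[\cite{Bul17,Zhu20,BOP18}; see also the survey~\cite{BKW17}]\label{thm:dichotomy}
Let $\Delta$ be a finite set of relations over $D$.
\begin{enumerate}
\item If $\Delta$ has a Siggers polymorphism, then $\CSP(\Delta)$ is in P.
\item Otherwise $\Delta$ pp-constructs $3$-SAT. That is, there are an integer $b$, maps $\alpha\colon\{0,1\}\to D^b$ and $\beta\colon D^b\to\{0,1\}$, and for each of the eight types of clause a pp-formula over $\Delta$ with three $b$-tuples of free variables, such that $\alpha$ sends solutions of the clause to solutions of the formula and $\beta$ sends solutions of the formula to solutions of the clause.
\end{enumerate}
\end{theorem}

In the first case, a solution can also be found in polynomial time~\cite{Coh04}.

\begin{lemma}\label{lem:hard}
Let $\Gamma$ be a core with $t=t(\Gamma)<\infty$, and fix $\delta>0$. A $3$-CNF formula with $M$ clauses can be transformed in polynomial time into an instance $\Phi$ of $\CSP(\Gamma)$ on $O(M)$ variables. If the formula is satisfiable, then so is $\Phi$. If it is $\delta$-unsatisfiable, then $\opt(\Phi)=\Omega(M^{-(t-1)})$.
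\end{lemma}

\begin{proof}
Apply the second part of Theorem~\ref{thm:dichotomy} to $\Gamma_t$. Replace each Boolean variable by $b$ variables and each clause by its pp-formula, with fresh quantified variables. Then identify variables as required by the equalities. This gives a list $\Theta$ of $O(M)$ constraints from $\Gamma_t$, possibly with repetitions. Let $Y$ be the set of variables occurring in $\Theta$.

If the formula is satisfiable, then $\alpha$ gives a solution of $\Theta$. Conversely, any assignment gives a Boolean assignment through $\beta$, and each violated clause accounts for a different violated entry of $\Theta$. So if the formula is $\delta$-unsatisfiable, every assignment violates at least $\delta M$ entries.

Write each entry of $\Theta$ as a \emph{pattern} $(R,p)$. Here $R\in\Gamma$ and $p\in(Y\cup D)^r$, and between $1$ and $t$ coordinates of $p$ lie in $Y$. Add the \emph{anchor patterns} $(R,p)$ for all $R\in\Gamma$ and $p\in R$.

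Choose $z=\Theta(M)$ at least as large as the total number of occurrences of variables in $\Theta$. For $y\in Y$, create a set $Z_y$ with one new variable for each occurrence of $y$. For $a\in D$, create a set $Z_a$ of $z$ new variables. Add unused variables to make the total $n=(q+1)z$. For every pattern $(R,p)$, the instance $\Phi$ contains all constraints
\[
(R,e)\qquad\text{with }e\in Z_{p_1}\times\dots\times Z_{p_r}.
\]
A solution of $\Theta$ gives a solution of $\Phi$: copy the value of $y$ to $Z_y$, and give $Z_a$ the value $a$.

Suppose that the formula is $\delta$-unsatisfiable, and fix an assignment to $\Phi$. For $u\in Y\cup D$, let $h(u)$ be a most frequent value on $Z_u$. A pattern with $h(p)\notin R$ yields at least $q^{-r}\prod_i|Z_{p_i}|$ violated constraints, and distinct patterns yield distinct constraints.

If the restriction of $h$ to $D$ does not preserve $\Gamma$, then an anchor pattern yields $\Omega(n^r)$ violations. Otherwise this restriction is an automorphism, since $\Gamma$ is a core. Applying its inverse to the whole assignment does not change the violated constraints, so we may assume that $h$ is the identity on $D$.

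Now $h$ violates at least $\delta M$ entries of $\Theta$. Consider a violated pattern that is repeated $w$ times in $\Theta$. Each of its variables $y$ has $|Z_y|\ge w$, and it has at least $r-t$ constant coordinates. It therefore yields at least $q^{-r}wz^{r-t}$ violations. In total there are at least $q^{-r}\delta Mz^{r-t}=\Omega(n^r/M^{t-1})$ violations.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sect:proof1}

We can now prove the theorem in its precise form.

\begin{thmone}[Precise formulation]
Let $t=t(\Gamma)$. If $t=\infty$, then $\CSP(\Gamma)$ has a one-sided $\epsilon$-tester with running time $\poly(1/\epsilon)$. If $t<\infty$, there is a constant $C$ such that the following hold for $\epsilon<1/3$.
\begin{enumerate}
\item There is a one-sided $\epsilon$-tester with running time $\exp(O(\epsilon^{-1/(t-1)}\log^C(1/\epsilon)))$.
\item Under Gap-ETH, no tester has running time $\exp(o(\epsilon^{-1/(t-1)}))$.
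\item Under ETH, no tester has running time $\exp(O(\epsilon^{-1/(t-1)}/\log^C(1/\epsilon)))$.
\end{enumerate}
\end{thmone}

\begin{proof}
We may assume that $\Gamma$ is a core. Let $s$ be given by Lemma~\ref{lem:sample} with $\eta=\epsilon/2$. If $n\ge s$, let $\Phi'=\Phi_X$ for a random $X$. Otherwise let $\Phi'=\Phi$; the case $n=1$ is trivial. If $\Phi$ is satisfiable, then so is $\Phi'$. If $\Phi$ is $\epsilon$-far, then $\Phi'$ is $\epsilon/2$-far with probability at least $9/10$.

When $t=\infty$, the language $\Gamma\subseteq\Gamma_r$ is tractable, and the tester decides in polynomial time whether $\Phi'$ is satisfiable.

When $t<\infty$, apply Lemma~\ref{lem:container} to $\Phi'$ with parameters $\epsilon/2$ and $j=t-1$. The language $\Gamma_{t-1}$ has a Siggers polymorphism, so each container can be solved in polynomial time. The tester accepts if and only if some container is satisfiable. By the first property of the lemma, it accepts whenever $\Phi'$ is satisfiable. By the second, it rejects whenever $\Phi'$ is $\epsilon/2$-far. Since $\log s=O(\log(1/\epsilon))$, the running time is as claimed.

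For the lower bounds, run a tester on the instance of Lemma~\ref{lem:hard}, with $\epsilon$ a small constant times $M^{-(t-1)}$. It solves the gap problem, and $\epsilon^{-1/(t-1)}=\Theta(M)$. The two assertions follow from the two hardness statements in Section~\ref{sect:hard}.
\end{proof}

\begin{proof}[Proof of Theorem 1']
Pass to the core, and apply Lemma~\ref{lem:container} to the whole instance with $j=t-1$ and $\epsilon=\min\{1,\delta m/n^r\}$. Some container is satisfiable. Find one and output any of its solutions.
\end{proof}

\begin{remark}
We justify the table in the introduction. For graph coloring, $r=2$ and the problem is NP-complete, so $t=2$. Every Boolean relation of arity at most two is defined by a $2$-CNF formula, so $t\ge3$ for every Boolean language. For $k$-SAT and hypergraph $2$-colorability, $\Gamma_3$ contains an NP-complete language: $3$-SAT, not-all-equal $3$-SAT, or monotone $3$-SAT. Thus $t=3$.

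For the last row, take the single Boolean relation
\[
\{(x,\dots,x,y,z):x+y+z=1\}
\]
of arity $r\ge3$, with $x$ repeated $r-2$ times. It is a core and it expresses $1$-in-$3$ SAT. Fixing any coordinate fixes one of $x,y,z$, and leaves a relation defined by a $2$-CNF formula. Hence $t=r$.
\end{remark}

\begin{remark}
The lower bounds do not depend on $n$ being small or on constraints with repeated variables. Replacing every variable by many copies preserves satisfiability. By the plurality argument above, it decreases $\opt$ by a factor of at most $q^r$. We can then delete the constraints with repeated variables, which changes $\opt$ by $O(1/n)$. In particular, the bounds hold for simple graphs and hypergraphs.
\end{remark}

\section{Estimating the Distance to Satisfiability}

We first construct hard instances of Max-Cut, and then reduce them to every other hard Boolean language.

\subsection{Hard Instances of Max-Cut}

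The random signs below embed $\ell_2$ approximately into $\ell_1$. Such embeddings have been used before to prove hardness for matrix norms~\cite{BGGLT19}. Here the point is that the resulting matrix has bounded entries, so a dense graph can represent it.

\begin{lemma}\label{lem:maxcut}
Fix $\delta>0$. There is a randomized polynomial-time algorithm that transforms a $3$-CNF formula with $M$ clauses into a simple graph $G$ on $n=\Theta(M^3)$ vertices and a threshold $\tau$. For a constant $c>0$ and all large $M$, the following holds with probability at least $0.98$.
\begin{enumerate}
\item If the formula is satisfiable, then $\maxcut(G)/n^2\ge\tau+c/\sqrt M$.
\item If it is $\delta$-unsatisfiable, then $\maxcut(G)/n^2\le\tau-c/\sqrt M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with the usual reduction to not-all-equal constraints. Introduce one global variable $z$. Replace each clause $\ell_1\vee\ell_2\vee\ell_3$ by the triples $(\ell_1,\ell_2,w)$ and $(\neg w,\ell_3,z)$, with a fresh variable $w$. Some value of $w$ makes both triples nonconstant if and only if $\ell_1,\ell_2,\ell_3,z$ are not all equal.

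List the three pairs of literals from every triple, giving $6M$ pairs. For a $\pm1$ assignment $x$, let $\cut(x)$ count the listed pairs whose literals differ, and put $c^*=\max_x\cut(x)$. Negating all the variables does not change $\cut(x)$, so we may take $z$ to be false. Thus $c^*=4M$ for a satisfiable formula, and $c^*\le(4-2\delta)M$ for a $\delta$-unsatisfiable one.

\paragraph{A bounded matrix.}
For $\xi\in\{\pm1\}^{6M}$, define the linear form
\[
\Lambda_\xi(x)=\sum_{p=(\ell,\ell')}\xi_p\,\frac{\ell(x)-\ell'(x)}2=\sum_ia_i(\xi)x_i.
\]
If variable $i$ occurs $d_i$ times in the listed pairs, then $|a_i(\xi)|\le d_i/2$ and $\sum_id_i=12M$. Let $\varphi(k)$ be the expected absolute value of a sum of $k$ independent uniform signs. This function is nondecreasing, and $\varphi(k)=(1+o(1))\sqrt{2k/\pi}$. For $\pm1$ assignments $x$, we have $\E_\xi|\Lambda_\xi(x)|=\varphi(\cut(x))$.

Put $N=12M^3$. Let $P$ contain $d_iM^2$ copies of each variable $i$, so that $|P|=N$. Let $Q$ index $N$ independent uniform sign vectors $\xi^v$. If $u\in P$ is a copy of $i$ and $v\in Q$, set $W(u,v)=a_i(\xi^v)/d_i$. Then $|W(u,v)|\le1$. Define
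\[
\omega=\max_{x\in[-1,1]^P,\ y\in[-1,1]^Q}\frac1{N^2}\sum_{u,v}W(u,v)x_uy_v.
\]
Let $\bar x_i$ be the average of $x$ over the copies of $i$. Maximizing over $y$ gives
\[
\omega=\max_{\bar x}\frac1N\sum_{v\in Q}\frac{|\Lambda_{\xi^v}(\bar x)|}{12M}.
\]
By convexity, we may restrict $\bar x$ to the $2^{O(M)}$ sign vectors. Each summand lies in $[0,1]$. Hoeffding's inequality and a union bound show that, with probability at least $0.99$,
\begin{equation}\label{eq:omega}
\omega=\frac{\varphi(c^*)}{12M}+O\big(\sqrt{M/N}\big)=\frac{\varphi(c^*)}{12M}+O(1/M).
\end{equation}

\paragraph{The graph.}
Take the vertex set $(P\cup Q)\times\{\pm1\}$, so that $n=4N$. For $u\in P$ and $v\in Q$, join $(u,\sigma)$ to $(v,\sigma')$ with probability $(1-\sigma\sigma'W(u,v))/2$. Join every other pair with probability $1/2$. All these choices are independent.

Describe a cut by a $\pm1$ function $X$ on the vertices. Put $x_u=(X(u,1)-X(u,-1))/2$ for $u\in P$, and define $y_v$ in the same way for $v\in Q$. The expected size of this cut is
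\[
\frac{n^2-\big(\sum_aX(a)\big)^2}8+\sum_{u,v}W(u,v)x_uy_v.
\]
This is at most $n^2/8+N^2\omega$. Equality is attained by taking optimal sign vectors $x,y$ and setting $X(u,\sigma)=\sigma x_u$ and $X(v,\sigma)=\sigma y_v$.

By Hoeffding's inequality and a union bound, with probability at least $0.99$ every cut is within $O(n^{3/2})$ of its expectation. Together with~\eqref{eq:omega}, this gives
\[
\frac{\maxcut(G)}{n^2}=\frac18+\frac{\varphi(c^*)}{192M}+O(1/M).
\]
Finally, $\varphi(4M)-\varphi(\lfloor(4-2\delta)M\rfloor)=\Omega(\sqrt M)$. Let $\tau$ be the midpoint of the two corresponding values of the main term.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:est}}\label{sect:proof2}

An empty relation adds the same amount to the cost of every assignment, so we assume that all relations are nonempty. Call a Boolean language \emph{easy} if all its relations contain the all-zero tuple, or all contain the all-one tuple, or the violation function $a\mapsto\mathbf 1[a\notin R]$ is submodular for every $R\in\Gamma$.

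\begin{thmtwo}[Precise formulation]
If a Boolean language is easy, then $\opt(\Phi)$ can be estimated within $\pm\epsilon$, with probability at least $2/3$, in time $\poly(1/\epsilon)$. For every other Boolean language, and for Max-Cut in simple graphs, time $\exp(O(\epsilon^{-2}))$ suffices. In these cases Gap-ETH rules out time $\exp(o(\epsilon^{-2}))$, and ETH rules out time $\exp(O(\epsilon^{-2}/\log^C(1/\epsilon)))$ for some constant $C$.
\end{thmtwo}

\begin{proof}
For an easy language, the optimum of the sample in Lemma~\ref{lem:sample} is either zero or can be found in polynomial time by submodular minimization~\cite{GLS81}. For the general upper bound, run the algorithm of~\cite{MS08,Yar14} on the sample. On $s$ variables, it achieves additive error $\epsilon s^r$ in time $\poly(s/\epsilon)+2^{O(1/\epsilon^2)}$. The lower bounds for Max-Cut follow from Lemma~\ref{lem:maxcut} with $\epsilon=c/(2\sqrt M)$.

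It remains to reduce the graphs of Lemma~\ref{lem:maxcut} to a language $\Gamma$ that is not easy. We first find three slices.

Some relation omits the all-one tuple. Start from one of its tuples and change zeros to ones until the relation is violated. The last step gives a unary slice with violation function $x$. Symmetrically, there is a unary slice with violation function $1-x$. A function on the Boolean cube is submodular if all its restrictions to two coordinates are. So there is also a binary slice with violation function
\[
g(x,y)=g(0,0)+\beta x+\gamma y+\alpha xy,\qquad \alpha\in\{1,2\},\quad |\beta|,|\gamma|\le1.
\]
Subtracting $(\beta+\alpha/2)x+(\gamma+\alpha/2)y$ from $g$ leaves a constant minus $\frac\alpha2\mathbf 1[x\ne y]$. Hence, for some constant $\kappa$, the function
\begin{equation}\label{eq:xor}
\kappa-\tfrac\alpha2\,\mathbf 1[x\ne y]
\end{equation}
is the sum of $g$ and nonnegative multiples of the unary violation functions in $x$ and in $y$, with coefficients at most $2$.

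Given $G$ on $n$ vertices, we build a weighted instance on $V(G)\cup Z_0\cup Z_1$, where $|Z_0|=|Z_1|=n$. Let $\lambda>0$ be a small constant. For every $R\in\Gamma$ and $a\in R$, give weight $1$ to all the \emph{anchor constraints} $(R,e)$ with $e\in Z_{a_1}\times\dots\times Z_{a_r}$.

For every edge of $G$, implement~\eqref{eq:xor} on its endpoints as follows. Fill each constant coordinate $a$ of a slice with a variable from $Z_a$, in all possible ways. Give each of the $n^{r-2}$ copies of the binary slice weight $\lambda$. For a unary term with coefficient $\theta$, add weight $\theta\lambda/n$ to each of its $n^{r-1}$ copies. Every non-anchor constraint then has weight $O(\lambda)$, which is at most $1$ if $\lambda$ is small.

We claim that some optimal assignment gives every variable of $Z_a$ the value $a$. Take an optimal assignment, and let $h(a)$ be a majority value on $Z_a$. If $h$ does not preserve $\Gamma$, then at least $(n/2)^r$ anchor constraints are violated. For small $\lambda$ this exceeds the total weight $O(\lambda n^r)$ of the other constraints, which contradicts optimality. So $h$ preserves $\Gamma$. It is not constant, because $\Gamma$ is not easy. It is therefore an automorphism, and after applying its inverse we may assume that it is the identity.

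By the two unary slices, each variable of $Z_0\cup Z_1$ with the wrong value lies in at least $(n/2)^{r-1}$ violated anchor constraints in which all the other variables have the right value. It lies in non-anchor constraints of total weight $O(\lambda n^{r-1})$. Correcting all the wrong values therefore does not increase the cost when $\lambda$ is small. This proves the claim.

It follows that the minimum violated weight is exactly
\[
\lambda n^{r-2}\big(\kappa|E(G)|-\tfrac\alpha2\maxcut(G)\big).
\]
Finally, include each constraint independently with probability equal to its weight. By Hoeffding's inequality and a union bound over the $2^{3n}$ assignments, with probability at least $0.99$ this changes the normalized optimum by $O(n^{(1-r)/2})$. Since $r\ge2$ and $n=\Theta(M^3)$, the change is $o(M^{-1/2})$. An estimate of $\opt(\Phi)$ within a small constant times $M^{-1/2}$ thus distinguishes the two cases of Lemma~\ref{lem:maxcut}, and the lower bounds follow.
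\end{proof}

\begin{thebibliography}{BGGLT19}
\small

\bibitem[AFKK03]{AFKK03}
N.~Alon, W.~Fernandez de la Vega, R.~Kannan, and M.~Karpinski. Random sampling and approximation of MAX-CSPs. \emph{J. Comput. Syst. Sci.}, 67(2), 2003.

\bibitem[AS03]{AS03}
N.~Alon and A.~Shapira. Testing satisfiability. \emph{J. Algorithms}, 47(2):87--103, 2003.

\bibitem[BGGLT19]{BGGLT19}
V.~Bhattiprolu, M.~Ghosh, V.~Guruswami, E.~Lee, and M.~Tulsiani. Approximability of $p\to q$ matrix norms: generalized Krivine rounding and hypercontractive hardness. In \emph{SODA}, 2019.

\bibitem[BHHS11]{BHHS11}
B.~Barak, M.~Hardt, T.~Holenstein, and D.~Steurer. Subsampling mathematical relaxations and average-case complexity. In \emph{SODA}, 2011.

\bibitem[BK26]{BK26}
I.~Bender and R.~Krauthgamer. Optimal sample complexity for Max-Cut. arXiv:2611.03205, 2026.

\bibitem[BKW17]{BKW17}
L.~Barto, A.~Krokhin, and R.~Willard. Polymorphisms, and how to use them. In \emph{The Constraint Satisfaction Problem: Complexity and Approximability}, Dagstuhl Follow-Ups 7, pages 1--44, 2017.

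\bibitem[BMS15]{BMS15}
J.~Balogh, R.~Morris, and W.~Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.}, 28(3):669--709, 2015.

\bibitem[BOP18]{BOP18}
L.~Barto, J.~Opr\v{s}al, and M.~Pinsker. The wonderland of reflections. \emph{Israel J. Math.}, 223, 2018.

\bibitem[BS24]{BS24}
E.~Blais and C.~Seth. New graph and hypergraph container lemmas with applications in property testing. In \emph{STOC}, 2024.

\bibitem[BS25]{BS25}
E.~Blais and C.~Seth. Testing graph properties with the container method. \emph{SIAM J. Comput.}, 54(6):1626--1642, 2025. Preliminary version in \emph{FOCS}, 2023.

\bibitem[Bul17]{Bul17}
A.~Bulatov. A dichotomy theorem for nonuniform CSPs. In \emph{FOCS}, 2017.

\bibitem[BW26]{BW26}
X.~Bei and W.~Wu. The optimizer's windfall: bounding hindsight gain under random restrictions. arXiv:2611.03468, 2026.

\bibitem[CAEKL15]{CAEKL15}
C.~Chan, A.~Al-Bashabsheh, J.~Ebrahimi, T.~Kaced, and T.~Liu. Multivariate mutual information inspired by secret-key agreement. \emph{Proc. IEEE}, 103(10), 2015.

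\bibitem[Coh04]{Coh04}
D.~Cohen. Tractable decision for a constraint language implies tractable search. \emph{Constraints}, 9(3), 2004.

\bibitem[Cre95]{Cre95}
N.~Creignou. A dichotomy theorem for maximum generalized satisfiability problems. \emph{J. Comput. Syst. Sci.}, 51(3), 1995.

\bibitem[Din07]{Din07}
I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM}, 54(3), 2007.

\bibitem[Din16]{Din16}
I.~Dinur. Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC TR16-128, 2016.

\bibitem[FK99]{FK99}
A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica}, 19(2), 1999.

\bibitem[FLP16]{FLP16}
D.~Fotakis, M.~Lampis, and V.~Paschos. Sub-exponential approximation schemes for CSPs: from dense to almost sparse. In \emph{STACS}, 2016.

\bibitem[GGR98]{GGR98}
O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{J. ACM}, 45(4):653--750, 1998.

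\bibitem[GLS81]{GLS81}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. The ellipsoid method and its consequences in combinatorial optimization. \emph{Combinatorica}, 1(2), 1981.

\bibitem[Gol26]{Gol26}
N.~Golowich. The fine-grained complexity of approximate Nash equilibrium and free games. Preprint, 2026. Cited from memory and not used in any proof.

\bibitem[IPZ01]{IPZ01}
R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.}, 63(4), 2001.

\bibitem[KW82]{KW82}
D.~Kleitman and K.~Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.}, 41(2):167--172, 1982.

\bibitem[MR17]{MR17}
P.~Manurangsi and P.~Raghavendra. A birthday repetition theorem and complexity of approximating dense CSPs. In \emph{ICALP}, 2017.

\bibitem[MS08]{MS08}
C.~Mathieu and W.~Schudy. Yet another algorithm for dense max cut: go greedy. In \emph{SODA}, 2008.

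\bibitem[NP25]{NP25}
R.~Nenadov and H.~T. Pham. Short proof of the hypergraph container theorem. \emph{Combin. Probab. Comput.}, 2025.

\bibitem[Soh12]{Soh12}
C.~Sohler. Almost optimal canonical property testers for satisfiability. In \emph{FOCS}, 2012.

\bibitem[ST15]{ST15}
D.~Saxton and A.~Thomason. Hypergraph containers. \emph{Invent. Math.}, 201(3):925--992, 2015.

\bibitem[Xu26]{Xu26}
B.~Xu. An improved bound for testing $k$-colorability. arXiv:2610.31489, 2026.

\bibitem[Yar14]{Yar14}
G.~Yaroslavtsev. Going for speed: sublinear algorithms for dense $r$-CSPs. arXiv preprint, 2014.

\bibitem[Zam23]{Zam23}
O.~Zamir. Algorithmic applications of hypergraph and partition containers. In \emph{STOC}, 2023.

\bibitem[Zhu20]{Zhu20}
D.~Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM}, 67(5), 2020.

\end{thebibliography}

\end{document}
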